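\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KTZero}{$\text{KT}_0$}
\newcommand{\KTOne}{$\text{KT}_1$}

\title{BFS, MIS, and Maximal Matching\\ with Truly Subquadratic Message Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study time-message trade-offs in the synchronous CONGEST model in which nodes start out knowing the identifiers of their neighbors (the \KTOne{} model). Graph sketches give spanning trees with a near-linear number of messages in this model. For breadth-first search (BFS), maximal independent set (MIS), and maximal matching, however, no algorithm was known that runs in polynomially many rounds and sends $O(n^{2-\eps})$ messages on dense $n$-node graphs. We give such algorithms for all three problems.

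They rest on one primitive, the \emph{neighborhood sum}, in which every node holds a number and learns the sum of the numbers of its neighbors. We show that this does not require using all $m$ edges. For every $\tau\in[1,n]$, all $n$ sums can be computed exactly in $\tO(\tau)$ rounds with $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages. With $D$ denoting the diameter, our results are as follows. The algorithms succeed with high probability.
\begin{enumerate}
\item \textbf{MIS and Maximal Matching.} Both take $\tO(\tau)$ rounds and $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages. For $\tau=n$ this is $\tO(n^{23/12})$ messages.
\item \textbf{BFS.} An exact BFS tree takes $\tO(D\tau)$ rounds and $\tO(\min\{m,n^2/\tau^{1/24}\})$ messages. For $\tau=n$ this is $\tO(n^{47/24})$ messages.
\item \textbf{Lower Bound.} Some slowdown is unavoidable. Every randomized algorithm that solves BFS, or just broadcast, in $O(D)$ rounds needs $\Omega(n^2/\log n)$ messages. The algorithm need not be comparison-based.
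\end{enumerate}
\end{abstract}

\section{Introduction}

Many distributed graph algorithms repeat a single step, in which each node tells its neighbors about its current state. The step takes one round, but it costs a message on every edge. Whether this cost can be avoided, and how much time it takes to avoid it, is a basic question about the relation between time and message complexity.

The answer depends on what the nodes know initially. In the \textbf{\KTZero{}} model they know nothing about their neighbors, and even broadcast needs $\Omega(m)$ messages~\cite{KPPRT}. In the \textbf{\KTOne{}} model they know the identifiers of their neighbors. The $\Omega(m)$ bound persists for algorithms that only compare identifiers~\cite{AGPV}. By hashing identifiers, King, Kutten, and Thorup~\cite{KKT} obtained a minimum spanning tree (MST) with $\tO(n)$ messages in $\tO(n)$ rounds.\footnote{$\tO$ suppresses factors polylogarithmic in $n$. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$.} Gmyr and Pandurangan~\cite{GP} and Ghaffari and Kuhn~\cite{GK} then traded messages for time. The tool of~\cite{GP} is a \emph{danner}, a sparse spanning subgraph that roughly preserves the diameter. It yields trade-offs for broadcast, leader election, MST, approximate minimum cut, and several verification problems.

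All of these problems reduce to finding an edge that leaves a set of nodes. Three other textbook problems have resisted this approach. A BFS tree would be the ideal danner, as observed in~\cite{GP}, yet BFS is the main global problem to which the technique of~\cite{KKT} has not been extended~\cite{DPRS}. For MIS, Pai et al.~\cite{PPPR} asked whether $o(m)$ messages suffice. They proved an $\Omega(n^2)$ bound for comparison-based algorithms and obtained a subquadratic algorithm only when nodes know their two-hop neighborhoods. The \KTOne{} question is listed as open for both MIS and maximal matching in~\cite{DPRS}.\footnote{These questions concern polynomially many rounds. With exponential time, $\tO(n)$ messages suffice for every graph problem, because data can be encoded in waiting times~\cite{Rob}.}

\emph{The question behind this paper is whether the nodes of a dense network can learn about the states of their neighbors with polynomially fewer messages than there are edges.} We show that they can.

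\subsection{Our Contributions and Comparison with Related Work}

Our main result (Theorem~\ref{thm:sum}) is a general way to save messages. \emph{For every $\tau\in[1,n]$, the network can multiply its adjacency matrix by a vector held by the nodes, exactly, in $\tO(\tau)$ rounds and with $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages.} Hence any algorithm in which nodes use only sums of their neighbors' values can be simulated at this cost per round. This includes every algorithm for the beeping model. We obtain the following results.
\begin{enumerate}
\item \textbf{MIS and Maximal Matching} (Theorem~\ref{thm:mis}). Both are solved in $\tO(\tau)$ rounds with $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages. The previous message bound in \KTOne{} was $\tO(m)$. This answers the question of~\cite{PPPR,DPRS} for dense graphs and separates general from comparison-based algorithms for MIS. A polynomial saving is available already in $n^{\eps}$ rounds, for any $\eps>0$ and regardless of the diameter.
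\item \textbf{BFS} (Theorem~\ref{thm:bfs}). An exact BFS tree is computed in $\tO(D\tau)$ rounds with $\tO(\min\{m,n^2/\tau^{1/24}\})$ messages. To our knowledge, no polynomial improvement over flooding was known. Near-linear bounds were known only for messages of unbounded size~\cite{DPRS}.
\item \textbf{Lower Bound} (Theorem~\ref{thm:lb}). For $T\le(\log n)/20$, broadcast or BFS in $T$ rounds requires $n^2/(2^{O(T)}\log n)$ messages on graphs of diameter at most $8$. Together with the previous item, this proves a time-message trade-off for BFS: $O(D)$ rounds force nearly quadratic communication, and more time makes it polynomially smaller. The bound also settles, up to a logarithmic factor, the question raised in~\cite{GP} of whether a BFS tree can be built in $O(D)$ rounds with $o(m)$ messages.
\end{enumerate}
We do not determine the optimal exponents. The lower bound also does not cover algorithms that lose a polylogarithmic factor in time.

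\subsection{High-Level Overview of Approach}

\textbf{Row and Column Summaries.}
Suppose a coordinator knows a vector $s$ and wants $s^{\top}A$, where each row and each column of $A$ is held by a separate player. The holder of a column could compute its entry of the product, but it would first have to receive all of $s$. We use the fact that each entry of $A$ is known twice.

Here is the smallest version of the idea. Index the rows by $x\in\{\pm1\}^d$ and take $d$ columns, one for each coordinate $i$. Write $s(x)=s^0_i(x)+x_is^1_i(x)$, where $s^0_i$ and $s^1_i$ do not depend on $x_i$. Row $x$ receives $d+1$ values of $s$ and returns the single number $R_x=\sum_iA(x,i)s^1_i(x)$. Now compare $\sum_xx_jR_x$ with entry $j$ of $s^\top A$. In the difference, each column $i$ is multiplied by a function that does not depend on $x_i$. So the coordinator can remove the error if each column sends half of its Fourier coefficients. Replacing single coordinates by sets of $5d/16$ coordinates makes the saving polynomial for both rows and columns.

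\medskip\noindent\textbf{Distributed Implementation.}
We split the dense part of the network into edge-disjoint subgraphs with about $\tau$ nodes each. In each of them, the danner construction provides trees with only about $\sqrt\tau$ inner nodes. The inner nodes can afford to exchange whole vectors, and together they play the coordinator.

\medskip\noindent\textbf{Lower Bound.}
We hide a few shortcuts in a cycle of dense random layers. A fast algorithm must find one of them. We decompose the set of graphs that produce a given transcript, one layer at a time, and conclude that adding a typical shortcut leaves a typical short transcript unchanged.

\subsection{Other Related Work}

Izumi, Kitamura, and Masuzawa~\cite{IKM} recently improved the trade-offs of~\cite{GP,GK} for MST and broadcast by means of spanners, which preserve distances only approximately. Robinson~\cite{Rob} proved \KTOne{} message lower bounds for computing spanners. Pai et al.~\cite{PPPR} solve $(\Delta+1)$-coloring with $\tO(n^{3/2})$ messages.

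Several of our ingredients have precedents. Cancelling the contributions of the two endpoints of an edge is the principle of graph sketches~\cite{AGM,KKT}. Our row summaries are dual to the encoding of data by a homogeneous polynomial and its low-order derivatives, which is used in private information retrieval~\cite{BIM,WY,HR}. Splitting monomials between two parties according to their degree appears in~\cite{BGKL,CLP}. Confining unwanted terms to a small subspace is the interference alignment used in storage codes~\cite{TWB}. The lower bound is in the spirit of the decomposition of rectangles into subcubes in~\cite{GLMWZ}.

\section{Preliminaries}

\subsection{Notation and Definitions}

We write $[k]=\{1,\dots,k\}$, and $\one[\cdot]$ is the indicator of a condition. Logarithms are binary, and $H$ is the binary entropy function. The \emph{inner} nodes of a rooted tree are the root and all nodes that have children.

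Let $\F$ be a prime field of size $\mathrm{poly}(n)$ whose order is odd and exceeds every identifier. In the \emph{neighborhood sum} problem, each node $u$ has an input $s_u\in\F$ and each edge $\{u,v\}$ has a weight $a_{uv}\in\F$ known to both endpoints. Every node $v$ must output $\sum_{u:\{u,v\}\in E}a_{uv}s_u$. Weights are $1$ unless stated otherwise.

\subsection{Model}

The network is a connected simple graph $G=(V,E)$ with $n$ nodes, $m$ edges, and diameter $D$. Nodes have distinct identifiers in $[\mathrm{poly}(n)]$. Each node knows $n$, its own identifier, and those of its neighbors, and it has private random bits. All nodes start together. In each synchronous round a node may send one message of $O(\log n)$ bits over each incident edge. This is the model of~\cite{GP}.

\subsection{Underlying Algorithms}

We use the following part of the danner construction. We state it for a subgraph with at most $k$ nodes. All logarithmic factors in it are taken to be $\log n$, so that the failure probability is polynomially small in $n$.

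\begin{theorem}[{\cite[Algorithm 1 and Lemmas 6, 7, 11, 13]{GP}}]\label{thm:gp}
Let $F\subseteq G$ have at most $k\le n$ nodes, each of which knows $k$ and its edges in $F$, and let $1\le\Delta\le k$. In $\tO(k/\Delta)$ rounds and with $\tO(\min\{|E(F)|,k\Delta\})$ messages one can w.h.p.\ compute the following.
\begin{itemize}
\item A set $C$ of $\tO(k/\Delta)$ centers. Let $U$ consist of $C$ and all nodes of degree at least $\Delta$ in $F$. Each node knows which of its $F$-neighbors are in $U$.
\item A subgraph $F'$ of $F[U]$ with $\tO(k\Delta)$ edges and the same connected components as $F[U]$, in which every node of $U\setminus C$ is adjacent to a center.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:trees}
Within the same bounds, one can also build a rooted spanning tree of every component of $F[U]$ such that the trees have $\tO(k/\Delta)$ inner nodes in total.
\end{lemma}
\begin{proof}
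Each node of $U\setminus C$ joins a center adjacent to it in $F'$, which partitions $U$ into stars. In particular, the components of $F'$ have diameter $O(|C|)$. Each component elects a leader in $\tO(|C|)$ rounds, using $\tO(|E(F')|)$ messages in total~\cite{KPPRT}. We then flood $F'$ star by star, starting at the leader's star. When a star is first reached, its center selects one edge over which this happened. The star edges and the selected edges form a spanning tree, which we root at the first center. Every inner node is a center or an endpoint of a selected edge, so there are at most $3|C|$ of them.
\end{proof}

\section{Distributed Neighborhood Sums}

We first construct the summaries and then implement them in the network.

\subsection{Row and Column Summaries}

Let $d$ be a positive multiple of $16$, and put $N=2^d$, $r=5d/16$, and $\ell=d/16$. Let $X=\{\pm1\}^d$, and let $Y$ be the family of $r$-element subsets of $[d]$. For $z\subseteq[d]$ write $x^z=\prod_{i\in z}x_i$. Every function $X\to\F$ is a unique linear combination of the monomials $x^z$.

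For $y,w\in Y$ and $\mu\subseteq y$ with $|\mu|\ge\ell$, define the integer
\[
P_{y,\mu}(w)=\one[\,y\setminus\mu\subseteq w\,]\cdot\binom{|w\cap\mu|-\ell}{|\mu|-\ell},
\]
where $\binom aj=a(a-1)\cdots(a-j+1)/j!$ also for negative $a$. Let $\mathcal P$ be the $\F$-span of the functions $w\mapsto\one[z\subseteq w]$ on $Y$ with $|z|\le r-\ell=d/4$.

\begin{lemma}\label{lem:selector}
We have $P_{y,\mu}\in\mathcal P$ and $P_{y,\mu}(y)=1$. If $w\neq y$ and $P_{y,\mu}(w)\ne0$, then $y\setminus\mu\subseteq w$ and $|w\cap\mu|<\ell$.
\end{lemma}
\begin{proof}
Let $j=|\mu|-\ell$. Vandermonde's identity gives
\[
\binom{|w\cap\mu|-\ell}{j}=\sum_{z\subseteq\mu,\ |z|\le j}\binom{-\ell}{j-|z|}\one[z\subseteq w],
\]
with integer coefficients. Multiplying by $\one[y\setminus\mu\subseteq w]$ produces sets of size at most $j+r-|\mu|=r-\ell$, so $P_{y,\mu}\in\mathcal P$. Also $P_{y,\mu}(y)=\binom jj=1$.

Suppose $w\ne y$ and $y\setminus\mu\subseteq w$. Since $|w|=|y|$, we have $y\not\subseteq w$, and hence $|w\cap\mu|-\ell<j$. As $\binom aj=0$ for $0\le a<j$, a nonzero value requires $|w\cap\mu|<\ell$.
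\end{proof}

Fix $s:X\to\F$ and a matrix $A\in\F^{X\times Y}$. For each $y\in Y$, expand $s$ in the coordinates of $y$:
\[
s(x)=\sum_{\mu\subseteq y}s_{y,\mu}(x)\,x^\mu,\qquad
s_{y,\mu}(x)=2^{-r}\sum_{x':\ x'_i=x_i\text{ for all }i\notin y}s(x')\,(x')^\mu .
\]
The function $s_{y,\mu}$ does not depend on the coordinates in $y$. Its value at $x$ is determined by the values of $s$ on the Hamming ball $B_x$ of radius $r$ around $x$.

The \emph{summary of row $x$} is the function
\[
R_x=\sum_{y\in Y}A(x,y)\sum_{\mu\subseteq y,\ |\mu|\ge\ell}s_{y,\mu}(x)\,x^{y\setminus\mu}\,P_{y,\mu}\ \in\ \mathcal P .
\]
The \emph{summary of column $y$} is the list of the numbers $\sum_xA(x,y)x^z$ for all $z$ in
\[
Z_y=\{z\subseteq[d]:|z\cap y|<\ell\}.
\]

\begin{lemma}\label{lem:identity}
For fixed $s$, the vector $s^\top A$ is a linear function of the row and column summaries.
\end{lemma}
\begin{proof}
For $y,w\in Y$ define
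\[
e_{y,w}(x)=\one[w=y]\,s(x)-x^w\sum_{\mu\subseteq y,\ |\mu|\ge\ell}s_{y,\mu}(x)\,x^{y\setminus\mu}P_{y,\mu}(w).
\]
Multiplying by $A(x,y)$ and summing over $x$ and $y$ gives
\begin{equation}\label{eq:decode}
\sum_xs(x)A(x,w)=\sum_xx^wR_x(w)+\sum_y\sum_xA(x,y)\,e_{y,w}(x).
\end{equation}
We claim that $e_{y,w}$ lies in the span of $\{x^z:z\in Z_y\}$.

If $w=y$, then $x^wx^{y\setminus\mu}=x^\mu$ and $P_{y,\mu}(w)=1$. Hence $e_{y,y}=\sum_{|\mu|<\ell}s_{y,\mu}\,x^\mu$, and each of its monomials has fewer than $\ell$ variables in $y$.

If $w\ne y$, consider a term with $P_{y,\mu}(w)\ne0$. By Lemma~\ref{lem:selector} we have $y\setminus\mu\subseteq w$, so $x^wx^{y\setminus\mu}=x^{w\cap\mu}x^{w\setminus y}$. Neither $x^{w\setminus y}$ nor $s_{y,\mu}$ involves a variable in $y$, and $|w\cap\mu|<\ell$. This proves the claim.

Thus $\sum_xA(x,y)e_{y,w}(x)$ is a linear combination of the entries of the summary of column $y$, with coefficients that do not depend on $A$. The lemma follows from~\eqref{eq:decode}.
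\end{proof}

It remains to count dimensions and pass to square matrices.

\begin{lemma}\label{lem:summaries}
For $N\times N$ matrices $A$ and vectors $s\in\F^N$ there are row and column summaries of $O(N^{11/12})$ field elements each, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The summary of row $x$ is a linear function of that row. The function depends only on $x$ and on the restriction of $s$ to a fixed set $B_x$ of at most $N^{11/12}$ indices.
\item The summary of a column is a linear function of that column. The function depends only on the index of the column.
\item For fixed $s$, the vector $s^\top A$ is a linear function of all the summaries.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify the rows with $X$. Split the columns into $\lceil N/|Y|\rceil\le 2N/|Y|$ blocks indexed by $Y$, padding with zero columns, and apply Lemma~\ref{lem:identity} to each block. The set $B_x$ is the same for all blocks.

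We have $0.896<H(5/16)<0.897$, $H(1/4)<0.812$, and $H(1/5)<0.722$. The standard entropy bounds on binomial coefficients give
\[
|B_x|\le N^{0.897},\quad \dim\mathcal P\le N^{0.812},\quad |Y|\ge\frac{N^{0.896}}{d+1},\quad
|Z_y|\le2^{d-r}2^{H(1/5)r}\le N^{0.914}.
\]
Over all blocks, a row summary therefore has at most $2(d+1)N^{0.916}$ entries. All these exponents are below $11/12$.
\end{proof}

\subsection{Implementation in the Network}

Fix $\tau\in[1,n]$. Let $Q$ be the power of two in $[n/\tau,2n/\tau)$, and let $k=\min\{n,\lceil c(\tau+\log n)\rceil\}$ for a large constant $c$. Let $N$ be the least power of $2^{16}$ that is at least $2k$, so $N=O(k)$, and let $J=\lfloor\log k\rfloor+1$. Algorithm~\ref{alg:sum} has a preprocessing part, which is run once, and a part that is run for each instance. Each step is allotted a number of rounds fixed in advance.

Nodes must be able to compute the matrix indices of their neighbors from identifiers, so we assign indices by hashing. A node of a subgraph $W$ is \emph{alone} under a function $h$ from identifiers to $[N]$ if no other node of $W$ has the same value. Suppose that each node of $W$ is alone under one of $h_1,\dots,h_J$, and let $W_\alpha$ be the set of nodes for which $\alpha$ is the first such index. For $\alpha,\beta\in[J]$ define
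\[
A_{\alpha\beta}(x,y)=\sum_{\substack{(u,v):\ \{u,v\}\in E(W)\\ h_\alpha(u)=x,\ h_\beta(v)=y}}a_{uv},
\qquad
s_\alpha(x)=\sum_{u\in W_\alpha:\ h_\alpha(u)=x}s_u .
\]
Row $x$ of $A_{\alpha\beta}$ is a sum of vectors, one for each node $u$ with $h_\alpha(u)=x$. Node $u$ can compute its vector from the identifiers of its neighbors. We call it the \emph{row part} of $u$. \emph{Column parts} are defined in the same way from $h_\beta$.

\begin{algorithm}[t]
\textbf{Preprocessing}
\begin{enumerate}
\item Apply Lemma~\ref{lem:trees} to $G$ with node bound $n$ and $\Delta=n/\tau$. Call the components of $G[U]$ \emph{regions}.
\item The root of each region broadcasts a random $\Theta(\log n)$-wise independent function from identifiers to $[Q]$. It assigns a \emph{group} to each node of the region. For $i\le j$, let $G_{ij}$ be formed by the edges of $G[U]$ whose endpoints lie in groups $i$ and $j$.
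\item Apply Lemma~\ref{lem:trees} to all $G_{ij}$ in parallel, with node bound $k$ and $\Delta=\sqrt k$. Each resulting component $W$ counts its nodes and edges along its tree. It becomes a \emph{piece} if $|E(W)|>|V(W)|k^{11/12}$. Edges of $G$ in no piece are \emph{direct}.
\item The root of each piece collects its identifiers and chooses $h_1,\dots,h_J$. It sends the functions to all nodes of the piece and the identifiers to the inner nodes.
\end{enumerate}
\textbf{Computing the sums}
\begin{enumerate}[start=5]
\item Each node $u$ with $s_u\neq0$ sends $s_u$ over its direct edges, and sends $(u,s_u)$ to the root of every piece that contains $u$.
\item A root that received an input forwards all received inputs to its inner nodes. Its piece then does the following for each $(\alpha,\beta)\in[J]^2$.
\begin{enumerate}
\item Each leaf $u$ receives from its parent the values of $s_\alpha$ on $B_{h_\alpha(u)}$.
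\item Each node summarizes its row part and its column part of $A_{\alpha\beta}$. Leaves send their two summaries to their parents.
\item Each inner node applies the linear map of Lemma~\ref{lem:summaries}(c) to each summary it holds, with all other summaries set to zero. The resulting vectors in $\F^N$ are added by a pipelined convergecast over the inner nodes.
\end{enumerate}
Finally, the root sends each $v\in W_\beta$ the value $\sum_\alpha(s_\alpha^\top A_{\alpha\beta})(h_\beta(v))$.
\item Each node adds the values received from its roots and the weighted inputs received over direct edges.
\end{enumerate}
\caption{Distributed Neighborhood Sums}\label{alg:sum}
\end{algorithm}

\begin{lemma}\label{lem:correct}
The preprocessing succeeds w.h.p. If it does, Algorithm~\ref{alg:sum} is correct on all inputs and weights.
\end{lemma}
\begin{proof}
Each group has expected size at most $\tau$. By Chernoff bounds for limited independence~\cite{SSS}, every $G_{ij}$ has at most $k$ nodes w.h.p. The endpoints of an edge of $G[U]$ lie in the same region, so both know which $G_{ij}$ contains the edge. A union bound covers all applications of Lemma~\ref{lem:trees}.

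For Step 4, fix a pairwise independent family of functions into $[N]$ with descriptions of $O(\log n)$ bits. Under a random member, a node is alone with probability at least $1-k/N\ge1/2$. The root can therefore choose each $h_\alpha$ to serve at least half of the remaining nodes, and $J$ functions suffice.

By linearity, the summaries of the parts of a row add up to the summary of that row, and the same holds for columns. Hence Step 6(c) delivers $s_\alpha^\top A_{\alpha\beta}$ to the root. Nodes of $W_\alpha$ are alone under $h_\alpha$, and a node $v\in W_\beta$ is alone under $h_\beta$. So entry $h_\beta(v)$ of this vector is the sum of $a_{uv}s_u$ over all $u\in W_\alpha$ with $\{u,v\}\in E(W)$. Summing over $\alpha$ accounts for all edges of $v$ in $W$. Finally, the pieces and the direct edges partition $E$.
\end{proof}

\begin{lemma}\label{lem:cost}
Each of the two parts of Algorithm~\ref{alg:sum} takes $\tO(\tau)$ rounds and $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages.
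\end{lemma}
\begin{proof}
Steps 1 and 2 take $\tO(\tau)$ rounds and $\tO(\min\{m,n^2/\tau\})$ messages. The at most $Q^2$ graphs $G_{ij}$ are edge-disjoint, so they do not delay one another. Step 3 takes $\tO(\sqrt k)$ rounds and $\tO(\min\{m,Q^2k^{3/2}\})$ messages.

A direct edge has an endpoint of degree below $n/\tau$ in $G$, or has an endpoint of degree below $\sqrt k$ in its $G_{ij}$, or lies in a component that did not become a piece. Hence there are at most $n^2/\tau+Q^2(k^{3/2}+k^{23/12})$ direct edges, and also at most $m$.

Consider a piece $W$. Its tree has $\tO(\sqrt k)$ inner nodes, and thus depth $\tO(\sqrt k)$. In Steps 4 to 6, a tree edge between inner nodes carries $\tO(k)$ messages, and a tree edge to a leaf carries $\tO(k^{11/12})$ messages by Lemma~\ref{lem:summaries}. With pipelining this takes $\tO(k)=\tO(\tau)$ rounds. The definition of a piece forces $|V(W)|>k^{11/12}$, so the number of messages is
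\[
\tO\bigl(k^{3/2}+|V(W)|k^{11/12}\bigr)=\tO\bigl(|V(W)|k^{11/12}\bigr),
\]
which is also $\tO(|E(W)|)$. The pieces of one $G_{ij}$ are node-disjoint, so the total over all pieces is $\tO(\min\{m,Q^2k^{23/12}\})$. The lemma follows from $Q^2k^{23/12}=\tO(n^2/\tau^{1/12})$.
\end{proof}

If all inputs are zero, Step 5 sends nothing and Step 6 does not start. We have proved our main theorem.

\begin{theorem}\label{thm:sum}
For every $\tau\in[1,n]$ there is a preprocessing algorithm that succeeds w.h.p., after which every instance of the neighborhood sum problem is solved exactly. The preprocessing and each instance take $\tO(\tau)$ rounds and $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages. An instance in which all inputs are zero uses no messages.
\end{theorem}

\section{Applications}

We use two kinds of sums. With inputs in $\{0,1\}$, each node learns how many of its neighbors lie in a given set. If this number is one, a second sum, in which the members of the set enter their identifiers, tells the node which neighbor it is.

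\subsection{Maximal Independent Set and Maximal Matching}

We adapt the MIS algorithm of Afek et al.~\cite{Afek} and a matching algorithm in the style of Israeli and Itai~\cite{II}. Initially all nodes are \emph{live}. Both algorithms run in stages $\Delta=2^{\lceil\log n\rceil},\dots,2,1$ of $\Theta(\log n)$ iterations each. The invariant is that every live node has at most $\Delta$ live neighbors when stage $\Delta$ begins. To maintain it w.h.p., it suffices that in each iteration a live node $v$ with more than $\Delta/2$ live neighbors stops being live with probability at least $1/16$.

\textbf{MIS.} Each live node marks itself with probability $p=1/(2\Delta)$. A marked node with no marked neighbor joins the independent set, and it and its neighbors stop being live. This takes two sums. For each live neighbor $u$ of $v$, consider the event that $u$ is the only marked node among the neighbors of $u$ and of $v$. These events are disjoint, and each has probability at least $p(1-p)^{2\Delta}\ge p/4$. So one of them occurs with probability at least $1/16$. After the last stage no two live nodes are adjacent, and all of them join the set.

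\textbf{Maximal Matching.} Each edge is sampled with probability $p=1/(4\Delta)$, pairwise independently, and both endpoints know the outcome. For the edges inside a region, the root broadcasts a fresh pairwise independent hash function on pairs of identifiers. For each of the at most $\min\{m,n^2/\tau\}$ other edges, one endpoint flips a coin and sends it. We give weight $1$ to sampled edges and $0$ to the others. With two sums, a live node that has exactly one sampled edge to a live neighbor identifies that neighbor, and it sends it a proposal. Nodes that propose to each other are matched and stop being live.

An edge between live nodes is matched with probability at least $p-2\Delta p^2=p/2$. These events are disjoint for the edges at $v$, so $v$ is matched with probability at least $1/16$. After the last stage the matching is maximal.

Each algorithm uses $O(\log^2n)$ sums, so Theorem~\ref{thm:sum} gives the following.

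\begin{theorem}\label{thm:mis}
For every $\tau\in[1,n]$, an MIS and a maximal matching can be computed w.h.p.\ in $\tO(\tau)$ rounds with $\tO(\min\{m,n^2/\tau^{1/12}\})$ messages. In particular, $\tO(n^{23/12})$ messages suffice in $\tO(n)$ rounds.
\end{theorem}

\subsection{Breadth-First Search}

Given a source, each node must learn its distance from the source and a parent on a shortest path. Let $V_i$ be the set of nodes at distance $i$. Call a node \emph{heavy} if its degree exceeds $\Delta=n/\tau^{1/24}$. The algorithm runs in phases of $\tO(\tau)$ rounds. At the start of phase $i$ the nodes of $V_0,\dots,V_i$ know their distances.

\textbf{Step 1:} Each node of $V_i$ that is not heavy notifies all its neighbors.

\textbf{Step 2:} The heavy nodes of $V_i$ use the decay technique of~\cite{BGI}. For each $j=1,\dots,\lceil\log n\rceil+1$ we repeat the following $\Theta(\log n)$ times. Each heavy node of $V_i$ becomes active with probability $2^{-j}$. With two sums, every node that has exactly one active neighbor identifies it.

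\textbf{Step 3:} A node that has no distance yet and has learned of a neighbor in $V_i$ takes distance $i+1$ and makes that neighbor its parent.

Suppose a node has $b\ge1$ heavy neighbors in $V_i$. For the $j$ with $2b\le2^j<4b$, exactly one of them is active with probability at least $1/8$. So w.h.p.\ all of $V_{i+1}$ is found in phase $i$. Termination is detected by an echo on the resulting tree, with $O(n)$ messages.

Step 1 sends at most $n\Delta=n^2/\tau^{1/24}$ messages over all phases. Step 2 sends messages only if $V_i$ contains a heavy node. In that case $|V_{i-1}|+|V_i|+|V_{i+1}|>\Delta$, which holds for at most $3n/\Delta=3\tau^{1/24}$ values of $i$. So Step 2 sends $\tO(\tau^{1/24}\cdot n^2/\tau^{1/12})=\tO(n^2/\tau^{1/24})$ messages in total.

To handle sparse graphs, the source first counts the edges over a danner. This takes $\tO(D+\tau)$ rounds and $\tO(\min\{m,n^2/\tau\})$ messages~\cite{GP}. It uses ordinary flooding if $m\le n^2/\tau^{1/24}$.

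\begin{theorem}\label{thm:bfs}
For every $\tau\in[1,n]$, a BFS tree can be computed w.h.p.\ in $\tO(D\tau)$ rounds with $\tO(\min\{m,n^2/\tau^{1/24}\})$ messages. In particular, $\tO(n^{47/24})$ messages suffice in $\tO(nD)$ rounds.
\end{theorem}

\section{A Lower Bound for Time-Optimal Algorithms}

We now show that a polynomial saving is impossible in $O(D)$ rounds. Let $n$ be large and $1\le T\le(\log n)/20$. For a small constant $c_0>0$, put
\[
L=4T+3,\qquad \lambda=8L^3,\qquad \eps=\frac1{40\lambda},\qquad \theta=\frac{\eps\,3^{-T}}{2L},\qquad
M=\Bigl\lfloor\frac{c_0\,n^2}{3^TL^8\log n}\Bigr\rfloor .
\]
Note that $M\ge n$ and $\theta\ge n^{-0.1}$.

\medskip\noindent\textbf{The Graph.}
The identifiers are $[n]$. Each node is placed independently in a uniformly random \emph{layer} in $\mathbb Z_L$. A pair of nodes in consecutive layers is a \emph{regular pair}, and it is an edge with probability $1/2$. Two layers are \emph{far} if their cyclic distance exceeds $T$. A pair of nodes in far layers is an edge, called a \emph{shortcut}, with probability $\lambda/n^2$. These choices are independent, and there are no other edges.

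W.h.p.\ every layer has at least $n/(2L)$ nodes, and any two nodes of a layer have a common neighbor. Given these sizes, every two far layers are joined by a shortcut except with probability $L^2e^{-2L}$. Since $L>2(2T+1)$, any two layers are both far from some third layer. Hence the diameter is at most $8$ with probability at least $0.99$.

\medskip\noindent\textbf{Local Runs.}
Fix a deterministic algorithm, and order its messages by round, sender, and receiver. The \emph{depth} of a node is the cyclic distance of its layer from layer $0$. Nodes of depth less than $T$ are \emph{active}. In the \emph{local run}, a node of depth $i$ sends only in rounds $1,\dots,T-i$, messages over shortcuts are sent but not delivered, and the run stops after $M$ messages. Its \emph{transcript} $\pi$ is the list of messages sent.

Until a shortcut is first used, a node of depth $i$ behaves in rounds $1,\dots,T-i$ as in the real run, by induction on the round. So if the first real message over a shortcut leaves layer $0$, is sent by round $T$, and is among the first $M$ messages, then it appears in $\pi$.

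The \emph{history} $h$ of an active node $u$ lists its layer, its shortcuts, the messages it sends, the messages delivered to it, and the point at which the run stops. We encode histories by a prefix-free code with $O(\log n)$ bits per item, and $|h|$ denotes the length. For $x\in\{0,1\}^{[n]\setminus\{u\}}$, let $f_{u,h}(x)=1$ if $u$ is consistent with $h$ when its neighbors are given by $x$ and the listed shortcuts, and let $f_{u,h}(x)=0$ otherwise. The function $f_{u,h}$ does not depend on the layers of the other nodes. Given the layers and the shortcuts, a transcript $\pi$ determines all histories $h_u$. By induction over the messages,
\begin{equation}\label{eq:rect}
\one[\text{the transcript is }\pi]=\prod_{u\text{ active}}f_{u,h_u}(x_u),
\end{equation}
where $x_u$ indicates the regular edges at $u$.

\medskip\noindent\textbf{States.}
For the analysis, \emph{mark} each node of depth greater than $T$ independently with probability $\theta$. A \emph{test pair} consists of a node of layer $0$ and a marked node. We give pairs independent random \emph{states} $z$.
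\begin{itemize}
\item A regular pair between depths $i$ and $i+1$, where $i<T$, has state $*$ with probability $t_i=3^{i-T}$. Otherwise its state is its edge bit. The pair is \emph{outward} for its endpoint of depth $i$ and \emph{inward} for the other endpoint.
\item A test pair has state $\circ$ with probability $\eps$ and state $*$ otherwise.
\end{itemize}
For a function $f$ of the neighborhood of $u$, let $f(x_{\rm in},z_{\rm out})$ be its average over the bits of the outward pairs in state $*$. Here the other outward bits are given by $z_{\rm out}$, the inward bits by $x_{\rm in}$, and all remaining coordinates are $0$.

\begin{lemma}\label{lem:decomp}
Fix a node $u$, a layer for it of depth $i<T$, and $f:\{0,1\}^{[n]\setminus\{u\}}\to\{0,1\}$. For each choice of layers and marks for the other nodes there is a function $g\ge0$ of the states of the pairs at $u$, such that the following hold.
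\begin{enumerate}[label=(\alph*)]
\item $\E[g\mid x_{\rm in},z_{\rm out}]=f(x_{\rm in},z_{\rm out})$.
\item If $\{u,v\}$ is a test pair, then $\E[g\cdot\one[z_{uv}=*]\mid z_{\rm out}]\le f^v(z_{\rm out})$, where $f^v$ is $f$ with coordinate $v$ fixed to $1$.
\item $\E[g^2]\le1$, where the expectation is over layers, marks, and states.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $g=f$ and process the nodes $v\ne u$ one at a time. The layer and mark of $v$ are revealed only when $v$ is processed. Fix all arguments other than $v$, and let $p_0,p_1$ be the current values at $x_v=0,1$. Put $p=\min\{p_0,p_1\}$ and $\sigma=(p_0-p_1)^2/4$. We replace the argument $x_v$ by the state of $\{u,v\}$ as follows.
\begin{itemize}
\item Outward pair: $g_0=p_0$, $g_1=p_1$, and $g_*=(p_0+p_1)/2$. The mean square is $(p_0^2+p_1^2)/2-t_i\sigma$.
\item Inward pair, with $t=t_{i-1}$: $g_*=p$ and $g_b=p+(p_b-p)/(1-t)$ for $b=0,1$. The mean square is $(p_0^2+p_1^2)/2+2t\sigma/(1-t)\le(p_0^2+p_1^2)/2+t_i\sigma$.
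\item Test pair: $g_*=p$ and $g_\circ=p+(p_0-p)/\eps$. The mean square is at most $p_0^2+4\sigma/\eps$.
\item Any other pair: the argument is dropped and the value is $p_0$.
\end{itemize}
All values stay nonnegative. The first and last operations are linear. The other two are undone by averaging over the new state, because $(1-t)g_b+tg_*=p_b$ and $(1-\eps)g_*+\eps g_\circ=p_0$. Linear operations on different arguments commute, so averaging in the reverse order of processing proves (a). The same argument proves (b) if we use $(1-\eps)g_*\le p_1$ at node $v$.

For (c), track the mean square of the current function, with the unprocessed bits independently equal to $1$ with probability $1/L$. It is initially at most $1$. If $i\ge1$, the outward and inward cases each have probability $1/L$, so the terms $\mp t_i\sigma$ cancel. If $i=0$, the outward case has probability $2/L$, the test case has probability at most $\theta$, and $4\theta/\eps=2t_0/L$. In both cases the expected new mean square is at most
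\[
\frac2L\cdot\frac{p_0^2+p_1^2}2+\Bigl(1-\frac2L\Bigr)p_0^2=\Bigl(1-\frac1L\Bigr)p_0^2+\frac1L\,p_1^2,
\]
which is the old one.
\end{proof}

\begin{lemma}\label{lem:hidden}
With probability at least $0.9$, none of the first $M$ messages of rounds $1,\dots,T$ is sent over a shortcut.
\end{lemma}
\begin{proof}
Let $g_{u,h}$ be obtained from $f_{u,h}$ by Lemma~\ref{lem:decomp}, and let $\|\cdot\|$ be the $L_2$ norm over states. By part (c) and Kraft's inequality, $\sum_{u,h}2^{-|h|}\|g_{u,h}\|^2$ has expectation at most $n$. So by the Markov and Chernoff bounds, the layers, marks, and shortcuts satisfy the following except with probability $O(1/n)$:
\begin{itemize}
\item $\|g_{u,h}\|^2\le n^22^{|h|}$ for all $u$ and $h$;
\item there are at most $n$ shortcuts;
\item the number $K$ of test pairs is at least $\theta n^2/(8L)$.
\end{itemize}
Fix such a choice, leaving the regular edges random. There are $2^{O(M\log n)}$ possible transcripts, and each has $\sum_u|h_u|=O(M\log n)$.

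Fix one of them, $\pi$, and write $f_u,g_u$ for its functions. In the expectation of~\eqref{eq:rect}, replace $f_u$ by $g_u$ depth by depth, from $T-1$ down to $0$. When depth $i$ is treated, the bits of its outward pairs enter the other factors only through their states, so we may average over the bits in state $*$. The states of its inward pairs and test pairs occur in no other factor. Distinct nodes of depth $i$ share no pair. Hence part (a) shows that the replacement preserves the expectation, and
\[
\Pr[\pi]=\E_z\prod_ug_u .
\]
We can therefore define a probability distribution on pairs $(\pi,z)$ by $P^*(\pi,z)=\Pr[z]\prod_ug_u(z)$.

Now add a test pair $\{u,v\}$ as a new shortcut, where $u$ is in layer $0$. Node $v$ is not active, so the only change in~\eqref{eq:rect} is that $f_u$ becomes $f_u^v$. Using part (b) at depth $0$, we find that $\pi$ now has probability at least $P^*(\pi,\ z_{uv}=*)$. None of the original transcripts contains a message from $u$ to $v$. So the probability $\phi(u,v)$ that $u$ sends to $v$ in the local run with this shortcut added satisfies
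\begin{equation}\label{eq:phi}
\phi(u,v)\le P^*(z_{uv}=\circ).
\end{equation}

Let $\mathcal B$ be the event that more than $2\eps K$ test pairs have state $\circ$. For independent states, $\Pr[\mathcal B]\le e^{-\eps K/3}$. Nodes whose depths have equal parity share no pair, and active nodes of odd depth are in no test pair. By Cauchy--Schwarz,
\[
P^*(\pi,\mathcal B)\le\Bigl\|\prod_{u\text{ even}}g_u\Bigr\|\cdot\Bigl\|\one_{\mathcal B}\prod_{u\text{ odd}}g_u\Bigr\|
=\Pr[\mathcal B]^{1/2}\prod_u\|g_u\|\le e^{-\eps K/6}\,2^{O(M\log n)}.
\]
We have $\eps K=\Omega(n^2/(3^TL^8))$. Summing over $\pi$ thus gives $P^*(\mathcal B)\le1/n$ if $c_0$ is small enough. By~\eqref{eq:phi}, the sum of $\phi$ over all test pairs is at most $2\eps K+O(n)$. The last term includes the test pairs that are already shortcuts.

Finally, average over layers, marks, and shortcuts. The excluded choices contribute $O(n)$. The function $\phi$ does not depend on the marks, and $\E K\le\theta n^2/L$. Hence
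\[
\E\sum_{u\text{ in layer }0}\ \sum_{v\text{ of depth}>T}\phi(u,v)\le\frac{2\eps n^2}{L}+O(n/\theta).
\]
Each such pair is a shortcut with probability $\lambda/n^2$, and conditioning on this is the same as adding it. So the local run sends a message from layer $0$ over a shortcut with probability at most $2\eps\lambda/L+O(\lambda/(\theta n))$. The same holds with any other layer in the role of layer $0$. A union bound over the layers gives $2\eps\lambda+o(1)<0.1$.
\end{proof}

\begin{theorem}\label{thm:lb}
Let $1\le T\le(\log n)/20$. Suppose a randomized algorithm solves broadcast within $T$ rounds and $M'$ messages, with probability at least $2/3$, on every $n$-node graph of diameter at most $8$. Then
\[
M'=\Omega\Bigl(\frac{n^2}{3^T\,T^8\log n}\Bigr).
\]
In particular, solving broadcast or BFS in $O(D)$ rounds requires $\Omega(n^2/\log n)$ messages.
\end{theorem}
\begin{proof}
Suppose $M'\le M$. Let node $1$ broadcast a uniformly random element of $[n]$ in our random graph. The algorithm succeeds within its bounds with probability at least $0.99\cdot2/3$. Lemma~\ref{lem:hidden} applies for each fixed value of the coins and of the element. So with probability greater than $1/2$ the algorithm succeeds without using a shortcut.

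Such a run coincides with the run in which no message over a shortcut is delivered. In the latter run, the view after $T$ rounds of a node in a layer far from that of node $1$ is independent of the element. That node is correct with probability at most $1/n$, a contradiction.

Given a BFS tree, each node notifies its parent and the element is sent down the tree. This solves broadcast with at most $9$ more rounds and $2n$ more messages, which proves the statement for BFS.
\end{proof}

\section{Conclusion}

Knowing the identifiers of one's neighbors is enough to compute exact neighborhood sums with a truly subquadratic number of messages. As a result BFS, MIS, and maximal matching have time-message trade-offs of the kind that danners provide for connectivity problems, and for BFS some loss in time is necessary.

Several questions remain. We have no reason to believe that the exponent $23/12$ is optimal. Shorter summaries in Lemma~\ref{lem:summaries} would improve all our algorithms. It is open whether $\tO(n)$ messages suffice for BFS or MIS in polynomial time, and whether anything can be saved on graphs with, say, $n^{3/2}$ edges. Finally, our lower bound loses a constant factor per round. Making the total loss polynomial in $T$ would show that broadcast in $\tO(D)$ rounds needs $n^2/\mathrm{polylog}(n)$ messages.

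\end{document}
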